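\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{\bf Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hp}{\mathbb{H}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\tr}{\mathfrak{t}}
\newcommand{\out}{\mathrm{out}}
\def\al{\alpha}
\def\om{\omega}
\def\ep{\varepsilon}
\def\ga{\gamma}
\def\La{\Lambda}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand\nl[2]{\|#2\|_{L^{#1}}}

\begin{document}
\title[The limits $\al\to0$ and $\nu\to0$ select different solutions]{The $\alpha$-Euler and Navier--Stokes equations can select different solutions of the 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

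\begin{abstract}
We construct a stationary Euler flow in the half-plane, with compactly supported vorticity in $L^p$ for all $p<\infty$, which separates the vanishing $\al$ limit from the vanishing viscosity limit. The no-slip Navier--Stokes solutions with this initial vorticity converge to the stationary flow as $\nu\to0$. The no-slip $\al$-Euler solutions with the same initial vorticity do not converge to it along any sequence $\al\to0$, on any time interval. We obtain the same result in the full plane. There is no forcing, and the initial vorticity depends neither on $\al$ nor on $\nu$.
\end{abstract}

\maketitle

\section{Introduction}

This article compares the limit $\al\to0$ of the two-dimensional $\al$-Euler equations with the limit $\nu\to0$ of the Navier--Stokes equations. We prove that, from one and the same initial vorticity, they can produce different solutions of the Euler equations. This happens in the half-plane with no-slip boundary conditions, and also in the full plane.

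Under no-slip conditions, convergence of $\al$-Euler to Euler was proved in \cite{LNTZ} for smooth data and in \cite{BI} for vorticity in $L^p$. Busuioc, Iftimie, Lopes Filho and Nussenzveig Lopes \cite{BILN} reached vortex sheets in the half-plane. For domains without boundary see \cite{BLT,Go,ACS}. With rough data these theorems give a weak solution along a subsequence, and they do not identify it. The stated motivation of \cite{BILN} is the analogy with vanishing viscosity, and its authors ask why the two limits seem to behave so differently. So far the $\al$ limit has appeared to be the tamer one. In our example the roles are reversed: the viscous limit ignores the wall, and the $\al$ limit does not.

More broadly, one would like to know whether the Euler solution obtained from a regularization depends on the regularization. In the plane it does not when the vorticity is bounded or nearly so, by Yudovich's theorem; see \cite{Yu,Ke}. For vortex sheets the question was studied numerically in \cite{HNP}, and through a Vlasov--Poisson analogue in \cite{MMZ}. Selection by viscosity was examined for shear flows in \cite{BTW}, and in \cite{ACM} for Vishik's forced example \cite{Vi}. Without forcing, nonuniqueness with vorticity in $L^p$, $p$ large, is the subject of recent preprints of Choi \cite{Ch}, Coiculescu \cite{Co} and Hou, Qin, Song and Zhang \cite{H1,H2}. To our knowledge, no initial datum was known for which two standard regularizations of the unforced 2D Euler equations have disjoint sets of limits.

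Our vortex has two parts. Its core is a sequence of concentric unstable rings, smaller and faster towards the center, each of which can excite the next larger one. This is Lorenz's cascade of errors \cite{Lo}. Cascades are also the mechanism in \cite{Ch,Co}, and \cite{Co} uses concentric rings. The second part is a smooth halo which vanishes to infinite order at its edge, where it touches the wall. The $\al$ filter spreads the halo with an exponential tail, and viscosity spreads it with a Gaussian tail. We tune the flatness of the edge so that the core can amplify the first tail but not the second.

The difficulty is that we cannot choose the perturbation, and that \emph{every} small $\al$ must be treated. For some $\al$ the fastest ring has size $\sqrt\al$, and for others two rings compete. Moreover, we do not know how a ring behaves after it saturates, so its effect on the larger rings might cancel. We show that, if the cascade stopped, the Laplace transform of the quadrupole moment of a saturated ring would vanish at the eigenvalues of the slower rings. We then exclude this by using a pole of that transform.

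The article is organized as follows. We state the results below, and collect preliminary facts in Section \ref{s-prel}. Sections \ref{s-lin} and \ref{s-nonlin} deal with a single ring. In Section \ref{s-data} we define the initial data and treat the viscous limit. In Section \ref{s-amb} we compute the perturbation created by the filter, and in Section \ref{s-onset} we show that it grows. The proof is completed in Section \ref{s-limit}. The last section contains comments and open problems.

Let $D$ be the half-plane $\hp=\{x_2>0\}$ or the plane $\R^2$. Let $u_0$ be divergence free, tangent to $\partial D$ and compactly supported, with $\om_0=\curl u_0\in L^p$ for all $p<\infty$. As in \cite{BILN}, the $\al$-Euler problem is
\begin{equation}\label{aE}
\left\{\begin{aligned}
&\partial_tq+u\cdot\nabla q=0,\qquad q(0,\cdot)=\om_0,\\
&\dive u=0,\qquad \curl(u-\al\Delta u)=q,\qquad u|_{\partial D}=0.
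\end{aligned}\right.
\end{equation}
We denote by $u_\al$, $q_\al$ a global solution, as constructed in \cite[Theorem 1]{BILN} for $\hp$ and in \cite{OS} for $\R^2$. These constructions preserve $L^p$ bounds on $q_\al$. Hence $u_\al$ is Lipschitz in space and $q_\al$ is carried by its flow. We denote by $u^\nu$ the Leray solution of
\begin{equation*}
\partial_tu+u\cdot\nabla u-\nu\Delta u=-\nabla p,\quad\dive u=0,\quad u|_{\partial D}=0,\quad u(0,\cdot)=u_0.
\end{equation*}
A flow is called \emph{circular} if its stream function is radial about some point. Circular flows are stationary solutions of the Euler equations.

\begin{theorem}[Half-plane]\label{t-half}
Let $D=\hp$. There is a circular flow $u_0$, supported in a closed disc tangent to $\partial\hp$ and smooth except at its center, with $\om_0\in L^p$ for all $p<\infty$, such that for every $T>0$:
\begin{enumerate}
\item[(a)] $u^\nu\to u_0$ in $C([0,T];L^2(D))$ as $\nu\to0$;
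\item[(b)] there is no sequence $\al\to0$ along which $u_\al\to u_0$ in the sense of distributions on $(0,T)\times D$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Full plane]\label{t-plane}
Let $D=\R^2$. There is a compactly supported stationary Euler flow $u_0$, smooth except at one point, with $\om_0\in L^p$ for all $p<\infty$, for which {\rm(a)} and {\rm(b)} hold for every $T>0$.
\end{theorem}

By \cite[Theorem 2]{BILN}, and by \cite{BLT,Go} in the plane, every sequence $\al\to0$ has a subsequence along which $u_\al$ converges to a weak Euler solution with initial vorticity $\om_0$. For our data, each of these solutions differs from the vanishing viscosity limit at arbitrarily small times.

\section{Notation and preliminary estimates}\label{s-prel}

From now on the origin is the center of the vortex, so that $\hp=\{d(x)>0\}$ with $d(x)=x_2+1$. We write $(r,\theta)$ for polar coordinates, $B_R$ for the disc $|x|<R$, $x^\perp=(-x_2,x_1)$, $e_2=(0,1)$ and
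\[\ell=\sqrt\al\le1.\]
The constants $c,C>0$ do not depend on $\al$ or $\nu$.

Let $G_\al$ be the fundamental solution of $1-\al\Delta$ in $\R^2$. Set $H_\al=\frac1{2\pi}\log|x|+\al G_\al$ and $K_\al=\nabla^\perp H_\al$, so that $\Delta H_\al=G_\al$. We allow $\al=0$, when $K_0=K$ is the Biot--Savart kernel. The kernel $K_\al=G_\al*K$ is odd, and
\begin{equation}\label{Kb}
|\nabla^jK_\al(x)|\le \frac{C_j}{|x|^{1+j}},\qquad |K_\al|\le\frac C\ell,\qquad \nl\infty{K_\al*f}^2\le C\nl1f\nl\infty f.
\end{equation}
If $\psi$ is radial with compact support, then $K_\al*\Delta\psi=G_\al*\nabla^\perp\psi$ is circular. It decays exponentially, on the scale $\ell$, away from the support of $\nabla\psi$.

The difference $K_\al-K$ is continuous in $\al\ge0$ with values in $L^1$. This gives a compactness property which we use often. If $\La_i\to\La$ and $g_i\rightharpoonup g$ weak-$*$ as bounded measures, then $K_{\La_i}*g_i\to K_\La*g$ in $L^1_{loc}$. The convergence is uniform if the $g_i$ are uniformly bounded functions supported in a fixed disc.

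We also use the symmetrization of Delort and Schochet \cite{De,Sc}:
\begin{equation}\label{sym}
\mathcal N_\al(\zeta,\chi)\equiv\int\zeta\,(K_\al*\zeta)\cdot\nabla\chi,\qquad |\mathcal N_\al(\zeta,\chi)|\le C\nl\infty{\nabla^2\chi}\nl1\zeta^2 .
\end{equation}

\begin{lemma}\label{l-far}
Let $\An=\{a\le|x|\le1\}$ with $0<a<1$. If $\int\zeta=0$ and $R>0$, then
\[R\int_{R\An}|K_\al*\zeta|\le C_a\int|y|^2|\zeta|+C_aR\Bigl|\int y\,\zeta\Bigr|.\]
\end{lemma}
\begin{proof}
Integrate $|K_\al(x-y)-K_\al(x)+y\cdot\nabla K_\al(x)|$ over $x\in R\An$. By \eqref{Kb}, the result is at most $C|y|^2/R$ if $|y|\le aR/2$. Otherwise it is at most $C(R+|y|)\le C|y|^2/R$. The two subtracted terms account for $\int\zeta$ and $\int y\,\zeta$.
\end{proof}

In the half-plane we use the formula of \cite[Section 5]{BILN}. In terms of stream functions, it says that the velocity in \eqref{aE} is
\begin{equation}\label{green}
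u=K_\al*q+\mathbf Rq,\qquad \mathbf Rq(x)=\nabla^\perp\int R_\al(x,y)q(y)\,dy,
\end{equation}
where
\[R_\al(x,y)=-H_\al(x-\bar y)+\frac\al{2\pi}\int_\R e^{i\xi(x_1-y_1)}(\xi_\al+|\xi|)\,\mathcal E(\xi,d(x))\,\mathcal E(\xi,d(y))\,d\xi .\]
Here $\bar y$ is the reflection of $y$ in $\partial\hp$, $\xi_\al=(\xi^2+1/\al)^{1/2}$ and $\mathcal E(\xi,d)=e^{-|\xi|d}-e^{-\xi_\al d}$. We have $\al(\xi_\al+|\xi|)\le1+2|\xi|$ and $|\partial_d^j\mathcal E|\le C_jd^{-j}e^{-|\xi|d/2}$. Therefore
\begin{equation}\label{Rb}
|\nabla_x^j\nabla_y^lR_\al(x,y)|\le C(1+d(x)^{-4}),\qquad j=1,2,
\end{equation}
for $l=0$ and all $y\in\hp$, and for $l\le2$ when $d(y)\ge1/2$. In the full plane \eqref{green} holds with $\mathbf R=0$.

\section{An unstable ring: linear analysis}\label{s-lin}

In this section and the next we work in $\R^2$, and $\La\ge0$ is the value of $\al$ in the units of the ring. For $m\ge1$, convolution with $-H_\La$ acts on the angular mode $m$ through the kernel
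\begin{equation}\label{Gam}
\begin{aligned}
\Gamma^\La_m(r,r')&=\int_0^\infty\frac{J_m(\xi r)J_m(\xi r')}{\xi(1+\La\xi^2)}\,d\xi\\
&=\frac1{2m}\Bigl(\frac{r_<}{r_>}\Bigr)^m-\mathsf I_m\Bigl(\frac{r_<}{\sqrt\La}\Bigr)\mathsf K_m\Bigl(\frac{r_>}{\sqrt\La}\Bigr).
\end{aligned}
\end{equation}
Here $r_<=\min(r,r')$, $r_>=\max(r,r')$, and $J_m,\mathsf I_m,\mathsf K_m$ are Bessel functions. The first line shows that $\Gamma_m^\La(r,r')$ is continuous on $(0,\infty)^2\times[0,\infty]$, with $\Gamma^\infty_m=0$. The two terms in the second line are the Green functions of $-\Delta$ and $-\Delta+1/\La$ on the mode $m$. Hence
\begin{equation}\label{Gb}
0\le\Gamma_m^\La\le\Gamma^0_m=\frac1{2m}\Bigl(\frac{r_<}{r_>}\Bigr)^m .
\end{equation}

Let $\Omega$ be smooth, radial and supported in $\An$. Write $d\Omega=\Omega'(r)\,dr$ and $V_\La=K_\La*\Omega=A_\La(r)x^\perp$. Since $\partial_1$ commutes with convolution,
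\begin{equation}\label{ang}
rA_\La(r)=-\int\Gamma_1^\La(r,r')\,r'\,d\Omega(r').
\end{equation}
The linearized operator is $L_\La g=-V_\La\cdot\nabla g-(K_\La*g)\cdot\nabla\Omega$. We denote its transpose by $L^*_\La$ and we set
\[T^\La_mf(r)=mA_\La(r)f(r)+m\int\Gamma_m^\La(r,r')f(r')\,d\Omega(r').\]
A direct computation gives
\begin{equation}\label{modes}
L_\La\Bigl(\frac{\Omega'}rfe^{im\theta}\Bigr)=\frac{\Omega'}r(-iT_m^\La f)e^{im\theta},\qquad L^*_\La(fe^{-im\theta})=(-iT_m^\La f)e^{-im\theta}.
\end{equation}
The operator $T_m^\La$ is symmetric for the bilinear form $\int f_1f_2\,d\Omega$. Its integral part is compact from $L^2(|d\Omega|)$ to $C([a,1])$. So its non-real spectrum consists of eigenvalues, which are the same in these two spaces and have the same multiplicities.

\begin{lemma}\label{l-ring}
There exist $a,\sigma>0$ and a smooth radial $\Psi\le0$ of compact support, with $\nabla\Psi$ supported in $\An$, such that $\Omega=\Delta\Psi$ has the following properties.
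\begin{enumerate}
\item[(a)] For $m\ne2$ and $\La\ge0$, the spectrum of $T^\La_m$ lies in $\{\im\tau<2\sigma/3\}$.
\item[(b)] For $\La\ge0$, the spectrum of $T_2^\La$ has at most one point $\tau_\La$ in $\{\im\tau\ge\sigma/2\}$. It is algebraically simple, $\im\tau_\La<9\sigma/8$, and its eigenfunction $h_\La$ satisfies $\int r^2h_\La\,d\Omega\neq0$.
\item[(c)] The eigenvalue $\tau_0$ exists and $\im\tau_0=\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We smooth a two-layer vortex of the type studied in \cite{Fl}, as is done in \cite{CFMS}, and we cut a hole in it. Let $\rho=3^{-1/2}$ and let $a$ be small. Let $\Omega$ increase from $0$ to $2/3$ on $I_0=[a,2a]$, decrease to $-1/3$ on $I_1=[\rho-a,\rho+a]$, increase to $0$ on $I_2=[1-a^2,1]$, and be locally constant elsewhere. The limiting step function has mean zero in $\R^2$, so we can choose the transition on $I_1$ to make $\int_{\R^2}\Omega=0$. Then $\int_0^r\Omega\,r'dr'\ge0$, so the stream function $\Psi$ which vanishes for $r\ge1$ is non-positive.

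In $L^2(|d\Omega|)$, the skew-adjoint part of $T_m^\La$ only couples intervals on which $\Omega'$ has opposite signs. By \eqref{Gb} its norm is at most $C(3/4)^m$, uniformly in $\La$ and in small $a$. So only finitely many $m$ need attention.

Fix $m$. Delete the coupling between $I_0$ and $I_1\cup I_2$, and the contribution of $I_0$ to \eqref{ang} on $I_1\cup I_2$. Then freeze the variables at $\rho$ on $I_1$ and at $1$ on $I_2$. This changes $T_m^\La$ by $o(1)$ in norm as $a\to0$, uniformly in $\La$. The new operator is the orthogonal sum of a self-adjoint operator and a real $2\times2$ matrix, which acts on functions constant on $I_1$ and on $I_2$. The off-diagonal entries of the matrix are $\frac m3\Gamma^\La_m(\rho,1)$ and $-m\Gamma^\La_m(\rho,1)$. By \eqref{Gb}, its eigenvalues satisfy
\[|\im\tau|\le3^{(2-m)/2}\sigma_*,\qquad\sigma_*=\frac1{6\sqrt3}.\]
For $m\ge3$ this bound is less than $2\sigma_*/3$. For $m=1$ the vector $(\rho,1)$ is in the kernel by \eqref{ang}, so both eigenvalues are real. For $m=2$ and $\La=0$ the matrix is
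\[\begin{pmatrix}1/6&1/18\\-1/6&1/6\end{pmatrix},\]
with eigenvalues $1/6\pm i\sigma_*$.

An eigenvector of a real $2\times2$ matrix for a non-real eigenvalue is not annihilated by any nonzero real linear form. Hence $\int r^2h\,d\Omega\ne0$ for the frozen problem with $m=2$. This holds uniformly on the compact set of $\La$ where $\im\tau\ge\sigma_*/4$. All these properties persist for small $a$, by continuity of Riesz projections.
\end{proof}

We fix this $\Omega$, and we put
\[\lambda_\La=-i\tau_\La,\qquad\lambda=\lambda_0,\qquad\beta=3\sigma/4,\qquad\Kc=\{\La\ge0\,;\ \re\lambda_\La\ge\beta\}.\]
Thus $\re\lambda=\sigma$. The operator $T_2^\La$ is norm continuous in $\La$ and tends to $0$ as $\La\to\infty$. So $\Kc$ is compact and $\lambda_\La$ is continuous on it.

The next lemma introduces the factor by which a ring multiplies a quadrupole placed in its hole.

\begin{lemma}\label{l-trans}
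For $\re z\ge\sigma/2$, $z\ne\lambda$, let $f_z=(z+iT_2^0)^{-1}r^2$ and
\[\tr(z)=1-\frac i2\int r^{-2}f_z\,d\Omega .\]
Then $\tr(z)\ne0$, and $\tr(z)=1+O(1/|z|)$ at infinity. Moreover $\int r^{-2}h_0\,d\Omega\ne0$.
\end{lemma}
\begin{proof}
The function $\psi=r^2-2i\int\Gamma_2^0f_z\,d\Omega$ equals $(z+2iA_0)f_z$ on $[a,1]$. It therefore solves
\[\psi''+\frac{\psi'}r-\frac{4\psi}{r^2}=\frac{2i\Omega'}{r(z+2iA_0)}\psi\qquad\text{on }(0,\infty).\]
It equals $\tr(z)r^2$ for $r<a$ and it is asymptotic to $r^2$ at infinity. So $\tr(z)\neq0$, by uniqueness for this ODE. The same argument, applied to $-2i\int\Gamma_2^0h_0\,d\Omega$, proves the last assertion. The expansion of $\tr$ follows from the Neumann series.
\end{proof}

\begin{lemma}\label{l-liou}
Let $g(s)$, $s\le s_0$, be real bounded measures on $\R^2$ which solve $\partial_sg=L_\La g$, with total variation at most $Ce^{\beta s}$. If $\La\notin\Kc$ then $g=0$. If $\La\in\Kc$ then
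\[g=\re\bigl(\mathsf c\,e^{\lambda_\La s}r^{-1}\Omega'h_\La e^{2i\theta}\bigr)\qquad\text{for some }\mathsf c\in\mathbb C.\]
\end{lemma}
\begin{proof}
Use Duhamel's formula from $s=-\infty$ along the flow of $V_\La$. It shows that $g$ is supported in $\An$ and is $O(e^{\beta s})$ in $L^{3/2}$. A second application gives the same bound in $L^2$.

On $L^2(\An)$, the operator $L_\La$ is a compact perturbation of a skew-adjoint operator. So its group has essential growth bound at most $0$, and any faster growth comes from isolated eigenvalues of finite multiplicity \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}. The corresponding generalized eigenfunctions are sums of functions of the form appearing in \eqref{modes} and of their conjugates. By Lemma \ref{l-ring}, the only eigenvalues with real part at least $\beta$ are $\lambda_\La$ and its conjugate, when $\La\in\Kc$. On the complementary invariant subspace the growth bound is less than $\beta$. Starting from a time which tends to $-\infty$, we see that this component of $g$ vanishes.
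\end{proof}

\section{An unstable ring: the nonlinear signal}\label{s-nonlin}

We now consider solutions which leave the ring at time $-\infty$. We need very little information on their later behavior.

\begin{proposition}\label{p-signal}
There exist $N\in\mathbb N$ and $\rho_0\in(0,1/4)$, depending only on $\Omega$, with the following property. Let $\La\ge0$ and $\beta<\mu'<\mu<\sigma$. Let $\zeta\in L^\infty(\R\times\R^2)$ be a nonzero solution of
\begin{equation}\label{eter}
\partial_s\zeta+(V_\La+K_\La*\zeta)\cdot\nabla\zeta=-(K_\La*\zeta)\cdot\nabla\Omega
\end{equation}
such that
\[\nl1{\zeta(s)}\le2\nl1\Omega,\qquad \int(1+|x|^2)|\zeta(s)|=O\bigl(\min(e^{\mu s},e^{\mu's})\bigr).\]
Then the function
\[\widehat Q(z)=\int_\R e^{-zs}\int r^2e^{-2i\theta}\zeta(s,x)\,dx\,ds,\qquad\mu'<\re z<\mu,\]
has at most $N$ zeros on the segment $[\frac34\lambda,\lambda]$. If $\La=0$, it has no zero on the segment $[(1-\rho_0)\lambda,\lambda]$.
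\end{proposition}
\begin{proof}
As in \cite{BGS}, we control the vorticity by the velocity. The drift in \eqref{eter} is divergence free and log-Lipschitz, so
\begin{equation}\label{L1}
\Bigl|\frac d{ds}\nl1\zeta\Bigr|\le\nl1{(K_\La*\zeta)\cdot\nabla\Omega}\le C\nl1\zeta .
\end{equation}
Hence $\sup_{s'\le s}e^{\beta(s-s')}\nl1{\zeta(s')}$ increases continuously from $0$ to $\infty$. Time translations do not move the zeros of $\widehat Q$. Given any $\delta>0$, we may therefore assume that
\begin{equation}\label{norm}
\sup_{s\le0}e^{-\beta s}\nl1{\zeta(s)}=\delta .
\end{equation}

For $\La\in\Kc$ and $\re z>\sigma/2$, let $f=(z-\lambda_\La)(z+iT_2^\La)^{-1}r^2$. This is holomorphic in $z$, also at $\lambda_\La$. Extend $f$ to all $r>0$ by
\[(z+2iA_\La)f=(z-\lambda_\La)r^2-2i\int\Gamma_2^\La f\,d\Omega,\]
and set $\Phi_z=fe^{-2i\theta}$. Note that $e^{-2i\theta}\int\Gamma_2^\La f\,d\Omega=-H_\La*(r^{-1}\Omega'\Phi_z)$, and that $A_\La$ is smooth on $\R^2$ and rapidly decreasing. Elliptic regularity then bounds $\nl\infty{\nabla^2\Phi_z}$, uniformly in $\La\in\Kc$ and locally uniformly in $z$. By \eqref{modes},
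\begin{equation}\label{testz}
\frac d{ds}\int\zeta\Phi_z=z\int\zeta\Phi_z-(z-\lambda_\La)\int r^2e^{-2i\theta}\zeta+\mathcal N_\La(\zeta,\Phi_z).
\end{equation}

At $z=\lambda_\La$ the function $f$ is the Riesz projection of $r^2$. It is a nonzero multiple of $h_\La$, because $\int r^2h_\La\,d\Omega\ne0$. The function $\varphi_\La=\Phi_{\lambda_\La}$ vanishes at infinity and depends continuously on $\La\in\Kc$. Put $p(s)=\int\zeta(s)\varphi_\La$, so that $p'=\lambda_\La p+\mathcal N_\La(\zeta,\varphi_\La)$. Since $\beta\le\re\lambda_\La<9\sigma/8<2\beta$, relations \eqref{sym} and \eqref{norm} give
\begin{equation}\label{pb}
|p(s)|\le e^{\beta s}\bigl(|p(0)|+C\delta^2\bigr)\qquad\text{for }s\le0.
\end{equation}

\begin{claim}
We have $\La\in\Kc$. Moreover $|p(0)|\ge c\delta$ if $\delta\le\delta_0$, where $c,\delta_0>0$ depend only on $\Omega$.
\end{claim}
\begin{proof}[Proof of Claim]
Otherwise there are solutions $\zeta_j$ satisfying \eqref{norm} with $\delta_j\to0$, such that either $\La_j=\La\notin\Kc$, or $\La_j\to\La$ in $\Kc$ and $p_j(0)/\delta_j\to0$. Choose $s_j\le0$ with $\nl1{\zeta_j(s_j)}\ge\frac12\delta_je^{\beta s_j}$, and set
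\[g_j(s)=\delta_j^{-1}e^{-\beta s_j}\zeta_j(s_j+s).\]
Then $\nl1{g_j(s)}\le e^{\beta s}$ for $s\le0$. By \eqref{sym} and the Ascoli theorem, a subsequence converges weak-$*$, for each $s\le0$, to a solution of $\partial_sg=L_\La g$. In the second case \eqref{pb} gives $\int\varphi_\La\,g(0)=0$, while $\int h_\La^2\,d\Omega\ne0$ because $\tau_\La$ is simple. So $g=0$ in both cases, by Lemma \ref{l-liou}. Now \eqref{L1} and dominated convergence yield
\[\frac12\le\nl1{g_j(0)}\le\int_{-\infty}^0\nl1{(K_{\La_j}*g_j)\cdot\nabla\Omega}\,ds\longrightarrow0,\]
which is absurd.
\end{proof}

Define
\[Z(z)=\int_\R e^{-zs}\mathcal N_\La(\zeta(s),\Phi_z)\,ds,\qquad\sigma/2<\re z<5\sigma/4.\]
We use \eqref{sym}, together with \eqref{norm} for $s\le0$ and $\nl1\zeta\le2\nl1\Omega$ for $s\ge0$. This shows that $Z$ is holomorphic and locally bounded, uniformly in $\zeta$ and $\La$. Multiplying \eqref{testz} by $e^{-zs}$ and integrating, we get
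\[Z(z)=(z-\lambda_\La)\widehat Q(z)\qquad\text{for }\mu'<\re z<\mu.\]

At $z=\lambda_\La$ the integral over $s\ge0$ equals $-p(0)$, because $p$ is bounded. The integral over $s\le0$ is $O(\delta^2)$. Fixing $\delta$ small, we obtain $|Z(\lambda_\La)|\ge c\delta/2$. So the functions $Z$ arising in this way form a normal family, and no limit of them vanishes identically. By Hurwitz's theorem, the number of their zeros on $[\frac34\lambda,\lambda]$ is bounded. If $\La=0$, equicontinuity gives a fixed neighborhood of $\lambda$ without zeros.
\end{proof}

\section{The initial data and the limit $\nu\to0$}\label{s-data}

Fix $b>1$ such that $b^{-N-4}>1-\rho_0$. Set $\eta=\log b$ and
\[\ga_j=b^j,\qquad r_j=\exp(-j^{3/2}),\qquad\om_j(x)=\ga_j\Omega(x/r_j)\qquad(j\ge j_0).\]
Here $j_0$ is so large that $\ga_{j_0}r_{j_0}\le1/8$ and $r_{j+1}\le ar_j/2$ for $j\ge j_0$. The \emph{core} is
\[\om_c=\sum_{j\ge j_0}\om_j=\Delta\psi_c,\qquad\psi_c=\sum_{j\ge j_0}\ga_jr_j^2\Psi(\cdot/r_j)\le0.\]
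It belongs to $L^p$ for all $p<\infty$.

For $0<\rho\le1$ and $L=\log(1/\rho)$, define the decreasing functions
\[\Theta(\rho)=\exp\bigl(\eta L^{2/3}\bigr),\qquad F(\rho)=\exp\bigl(\eta L^{2/3}+\tfrac12\eta^2L^{1/3}\bigr).\]
Thus $\Theta(r_j)=\ga_j$. As $\rho\to0$, both functions grow faster than any power of $L$ and slower than any power of $1/\rho$. For fixed $C,\vartheta>0$, Taylor's formula gives
\begin{equation}\label{tune}
\log\frac{F(C\rho\,\Theta(\rho)^\vartheta)}{\Theta(\rho)}=\eta^2\Bigl(\frac12-\frac{2\vartheta}3\Bigr)L^{1/3}+O(1).
\end{equation}
This tends to $+\infty$ for $\vartheta=5/8$ and to $-\infty$ for $\vartheta=7/8$.

The \emph{halo} has a smooth radial stream function $\psi^+\le0$, supported in $\{3/4\le|x|\le1\}$ and equal to $-e^{-F(1-|x|)}$ near the unit circle. It satisfies
\begin{equation}\label{flat}
|\nabla^j\psi^+(x)|\le C_j(1-|x|)^{-2j}e^{-F(1-|x|)}\qquad\text{in }B_1.
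\end{equation}
Let $\psi^-(x)=\psi^+(x+2e_2)$. We take $\psi_\out=\psi^+$ if $D=\hp$, and $\psi_\out=\psi^++\psi^-$ if $D=\R^2$. Finally, we set
\[\om_\out=\Delta\psi_\out,\qquad\psi_0=\psi_c+\psi_\out,\qquad u_0=\nabla^\perp\psi_0.\]
In $\R^2$ this flow consists of two circular flows in tangent discs, so it is stationary as well.

\begin{proof}[Proof of part {\rm(a)} of Theorems \ref{t-half} and \ref{t-plane}]
Consider first $D=\hp$. Let $\rho=\sqrt\nu$ and $\delta=\rho\,\Theta(\rho)^{5/8}$. Call a quantity \emph{negligible} if it is $O(e^{-R\Theta(\rho)})$ for every $R$. Multiplication by a power of $\nu$ preserves this property.

Let $v=e^{\nu t\Delta}u_0$ be the heat flow in $\R^2$. By \eqref{tune} and \eqref{flat}, $u_0$ and $\nabla u_0$ are negligible on $\{|x|\ge1-3\delta\}$. Since $\delta^2/\nu=\Theta(\rho)^{5/4}$, the heat kernel is negligible at distances larger than $\delta$, for $t\le T$. Hence $v$ and $\nabla v$ are negligible on $\{|x|\ge1-2\delta\}$.

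Let $\chi$ be a standard radial cutoff, equal to $1$ on $B_{1-2\delta}$ and supported in $B_{1-\delta}$. The field $\tilde v=\chi v$ is circular. So it is divergence free, and $\tilde v\cdot\nabla\tilde v$ is a gradient. It vanishes near $\partial\hp$, and both $(\partial_t-\nu\Delta)\tilde v$ and $\tilde v(0)-u_0$ are negligible in $L^2$.

In $B_1$ we have $|\nabla u_0(y)|\le C\Theta(|y|)\le C\Theta(\rho)(1+\rho/|y|)$. Therefore
\[\nl\infty{\nabla\tilde v(t)}\le C\Theta(\rho)(1+t^{-1/2}).\]
The energy estimate
\[\frac d{dt}\nl2{u^\nu-\tilde v}\le\nl\infty{\nabla\tilde v}\nl2{u^\nu-\tilde v}+\nl2{(\partial_t-\nu\Delta)\tilde v}\]
now shows that $u^\nu-\tilde v$ is negligible in $C([0,T];L^2)$. Since $\tilde v\to u_0$ in that space, (a) follows. In $\R^2$ we make this construction in each of the two discs and add the results.
\end{proof}

\section{The velocity felt by the core}\label{s-amb}

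From here to the end of Section \ref{s-limit} we assume that (b) fails. So $u_\al\to u_0$ in distributions on $(0,T)\times D$ along a sequence $\al\to0$. We drop the index $\al$ from $u$ and $q$, and we extract subsequences freely.

We have $q\to\om_0$ in distributions. By \eqref{Kb}, \eqref{Rb} and the $L^p$ bounds on $q$, the velocity is locally bounded uniformly in $\al$. Hence $q(t)\rightharpoonup\om_0$ weakly in $L^2$, uniformly in $t\in[0,T]$. Since $q(t)$ is a rearrangement of $\om_0$, the convergence is strong in every $L^p$, $1\le p<\infty$. It follows that $u\to u_0$ uniformly on $[0,T]\times B_{3/4}$.

Let $q_c$ and $q_\out$ be the images of $\om_c$ and $\om_\out$ by the flow. The field $u_0$ is circular in $B_1$. So, for small $\al$ and $t\le T$, the function $q_c$ is supported in $B_{1/4}$ and $q_\out$ vanishes in $B_{1/2}$. We set
\begin{gather*}
\zeta=q_c-\om_c,\qquad\zeta_\out=q_\out-\om_\out,\qquad U=u-K_\al*q_c,\\
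I(t)=\int x\,\zeta,\qquad M(t)=\int(\al+|x|^2)|\zeta|,\qquad M^*(t)=\max_{[0,t]}M .
\end{gather*}
Then
\begin{equation}\label{Mto0}
M^*(T)\to0 .
\end{equation}
Moreover $\int\zeta=0$, and $I'=\int q_cU$ because $K_\al$ is odd.

\begin{proposition}\label{p-amb}
Let $\kappa=0$ if $D=\hp$ and $\kappa=1$ if $D=\R^2$. There exist a harmonic function $P$ on $B_{1/2}$ with $\nabla^2P(0)\ne0$, and numbers $\ep=\ep_\al>0$ with
\begin{equation}\label{eps}
\log(1/\al)\ll\log(1/\ep)\ll\Theta(\ell),
\end{equation}
such that for $0\le t\le T$
\begin{equation}\label{amb}
|I(t)|+\|U(t)-\ep t^\kappa\nabla^\perp P\|_{C^1(B_{1/4})}\le CM^*(t)+\ep t^\kappa\bigl(Ct+o(1)\bigr)+\al\ep .
\end{equation}
\end{proposition}
\begin{proof}
Let $F_\al=\min_{0<\delta\le1}(F(\delta)+\delta/\ell)$. Taking $\delta=\ell\,\Theta(\ell)^{7/8}$ and using \eqref{tune}, we get $F_\al\ll\Theta(\ell)$. Separating $\delta\le\sqrt\ell$ from $\delta\ge\sqrt\ell$, we get $F_\al\gg\log(1/\al)$. So \eqref{eps} will follow from
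\begin{equation}\label{eps2}
\log(1/\ep)=(1+\kappa)F_\al+O(\log(1/\al)).
\end{equation}
Note that \eqref{eps} implies $e^{-c/\ell}\le\al^2\ep$ for small $\al$.

\emph{The half-plane.} We compute $W=\mathbf R\om_0$. Let $c_\al=\int\mathsf I_0(|y|/\ell)|\psi_0(y)|\,dy$. If $\al\Delta v=v$ near $\overline{B_1}$, the mean value property gives $\int v\psi_0=-c_\al v(0)$. Set
\[\ep=c_\al e^{-1/\ell}/\ell.\]
Then \eqref{eps2} holds, since $ce^x/\sqrt{1+x}\le\mathsf I_0(x)\le e^x$. We insert $\om_0=\Delta\psi_0$ in \eqref{green} and integrate by parts. The Fourier transform of $G_\al$ in $x_1$ is $e^{-\xi_\al|x_2|}/(2\al\xi_\al)$, and we find
\[W=\frac\ep{2\pi}\nabla^\perp\int_\R e^{i\xi x_1}e^{1/\ell-\xi_\al}\Bigl[\ell(\xi_\al+|\xi|)\mathcal E(\xi,d(x))+\frac{e^{-\xi_\al d(x)}}{2\ell\xi_\al}\Bigr]d\xi .\]
As in \eqref{Rb}, we have $|W|\le C\ep(1+d^{-4})$. For fixed $\xi$ we have $0\le\xi_\al-1/\ell\to0$. By dominated convergence, $W/\ep\to\nabla^\perp P$ in $C^1(B_{1/4})$, where
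\[P=\frac1{2\pi}\int_\R e^{i\xi x_1-|\xi|d(x)}d\xi=\frac1\pi\re\frac1{1-i(x_1+ix_2)}.\]

Next, since $K_\al*\om_0$ is circular,
\[(\partial_t+u\cdot\nabla)\zeta_\out=-\bigl[W+K_\al*(\zeta+\zeta_\out)+\mathbf R(\zeta+\zeta_\out)\bigr]\cdot\nabla\om_\out .\]
In the terms containing $\zeta$, we expand the kernels about $y=0$ and use $\int\zeta=0$. The function $d^{-4}\nabla\om_\out$ is bounded by \eqref{flat}. So \eqref{Kb} and \eqref{Rb} give
\[\frac d{dt}\nl1{\zeta_\out}\le C\bigl(\ep+|I|+M+\nl1{\zeta_\out}\bigr).\]
In the same way, from $U-W=K_\al*\om_\out+K_\al*\zeta_\out+\mathbf R(\zeta+\zeta_\out)$ we get
\[\|U-W\|_{C^1(B_{1/4})}\le C\bigl(e^{-c/\ell}+|I|+M+\nl1{\zeta_\out}\bigr).\]
As $|I'|\le C\|U\|_{L^\infty(B_{1/4})}$, Gronwall's lemma yields \eqref{amb}.

\emph{The full plane.} Let $V_\out=K_\al*\om_\out$, and let $\|\cdot\|_{-j}$ be the norm dual to $C^j_b(\R^2)$. We first study $f=-V_\out\cdot\nabla\om_\out$. Each halo alone is stationary for $K_\al$, and their sum is stationary for $K$. Since $K_\al-K=\al\nabla^\perp G_\al$, it follows that
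\begin{equation}\label{fchi}
\int f\chi=\al\iint\psi^+(x)\psi^-(y)\,\Delta_x\Delta_y\bigl[\nabla^\perp G_\al(x-y)\cdot(\nabla\chi(x)-\nabla\chi(y))\bigr]dx\,dy .
\end{equation}
We take $\|\chi\|_{C^3}\le1$, and we define
\begin{equation}\label{epsplane}
\ep=\ell^{-3}\iint\psi^+(x)\psi^-(y)\,G_\al(x-y)\,|x-y|\,dx\,dy .
\end{equation}
Write $\delta=1-|x|$ and $\delta'=1-|y+2e_2|$, so that $x_2-y_2\ge\delta+\delta'$. The phase
\[\phi=F(\delta)+F(\delta')+|x-y|/\ell\]
has minimum $2F_\al$. By \eqref{flat}, the integrands in \eqref{fchi} and \eqref{epsplane} are at most $(\al\delta\delta')^{-C}e^{-\phi}$. The set where $\min(\delta,\delta')<\al$ contributes $O(e^{-\Theta(\ell)})$. Thus $\ep\le\al^{-C}e^{-2F_\al}$, and the same argument bounds $\nl1f$ by this quantity. Integrating over two discs of radius $\ell$ next to a minimizer gives $\ep\ge\al^Ce^{-2F_\al}$. This proves \eqref{eps2} and $\nl1f\le\al^{-C}\ep$. It also shows that the set $\{\phi>2F_\al+\Theta(\ell)^{1/4}\}$ contributes $o(\ep)$ to both integrals.

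On the complementary set $F(\delta)\ll\Theta(\ell)$, so $\delta\ge\ell\,\Theta(\ell)^{5/8}$ by \eqref{tune}. There we also have $|x-y|\le\delta+\delta'+\ell\,\Theta(\ell)^{1/4}$ and $|x-y|\le\ell\,\Theta(\ell)$. Hence, uniformly on that set,
\[|x-y|/\ell\to\infty,\qquad\frac{x-y}{|x-y|}\to e_2,\qquad x,y\to-e_2 .\]
The term of \eqref{fchi} in which both Laplacians fall on $G_\al$ is then
\[\psi^+\psi^-\ell^{-3}G_\al\,|x-y|\,\bigl(\partial_1\partial_2\chi(-e_2)+o(1)\bigr).\]
The other terms are $O(\psi^+\psi^-\ell^{-2}G_\al)$, which is smaller by a factor $\ell/|x-y|$. We conclude that $f/\ep$ converges, in the norm $\|\cdot\|_{-3}$, to the functional $\chi\mapsto\partial_1\partial_2\chi(-e_2)$. So $K_\al*f/\ep\to\nabla^\perp P$ in $C^1(B_{1/4})$, with
\[P=\frac1{2\pi}\partial_1\partial_2\log|x+e_2|.\]

Outside $B_{1/2}$ we have $|K_\al*q_c|\le CX$, where $X=|I|+M+\al^2\ep$. From
\[(\partial_t+u\cdot\nabla)\zeta_\out=f-(K_\al*\zeta_\out+K_\al*q_c)\cdot\nabla\om_\out\]
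we get $\nl1{\zeta_\out}\le\al^{-C}\ep+C\int_0^tX$. Therefore $\nl1{\zeta_\out}^2\le\al^2\ep+C\int_0^tX$. We rewrite the equation as
\begin{multline*}
\partial_t\zeta_\out+V_\out\cdot\nabla\zeta_\out+(K_\al*\zeta_\out)\cdot\nabla\om_\out\\=f-\dive\bigl(\zeta_\out\,K_\al*\zeta_\out+q_\out\,K_\al*q_c\bigr).
\end{multline*}
The transpose of the operator on the left is transport by a smooth field plus a bounded operator on $C_b^3$, uniformly in $\al$. By duality and \eqref{sym},
\begin{align*}
\|\zeta_\out(t)\|_{-3}&\le C\ep t+C\int_0^tX,\\
\|\zeta_\out(t)-tf\|_{-4}&\le C\int_0^t\bigl(\|\zeta_\out\|_{-3}+X\bigr).
\end{align*}
Finally, $U=K_\al*\zeta_\out+O(e^{-c/\ell})$ in $C^1(B_{1/4})$. For $g$ vanishing in $B_{1/2}$ we have $\|K_\al*g\|_{C^1(B_{1/4})}\le C\|g\|_{-4}$. Together with $|I'|\le C\|U\|_{L^\infty(B_{1/4})}$ and Gronwall's lemma, this gives \eqref{amb}.
\end{proof}

\section{Onset of the instability}\label{s-onset}

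Along a subsequence, we can choose $n=n(\al)\to\infty$ such that
\begin{equation}\label{defn}
\al/r_n^2\to\La_*\in[0,\infty),\qquad r_{n+1}/\ell\to0 .
\end{equation}
Indeed, take $n$ with $r_nr_{n+1}\le\al<r_{n-1}r_n$, and replace it by $n-1$ if $\al/r_n^2\to\infty$. Note that $\ga_n$ is comparable to $\Theta(\ell)$.

We will compare $M$ with a barrier. Fix $\mu_n\in(\sigma b^{-3},\sigma b^{-2})$, independent of $\al$, and different from $\re\lambda_{\La_*}$ if $\La_*\in\Kc$. Set
\[\mu_k=\mu\equiv\sigma b^{-N-5/2}\quad(k<n),\qquad E_k=\ga_kr_k^4 .\]
For $y>0$, let $k(y)$ be the largest $k\in[j_0,n]$ such that $y<E_k$, and let $k(y)=j_0$ if there is none. The barrier is the increasing bijection $\Y:\R\to(0,\infty)$ defined by
\begin{equation}\label{barrier}
\Y'=\mu_{k(\Y)}\ga_{k(\Y)}\Y,\qquad\Y(0)=\ep\ga_n^{-\kappa-1/2}.
\end{equation}
The aim of this section is to prove that $M$ crosses $\Y$. For this we need an exact eigenfunction for the whole core. Let $L_c$ be the operator $L_\al$ of Section \ref{s-lin} with $\om_c$ in place of $\Omega$.

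\begin{lemma}\label{l-eig}
For $n'=n-1$ or for $n'=n-2$, there exists $\varphi=f(r)e^{-2i\theta}$ with $L_c^*\varphi=\lambda'\varphi$ and $\lambda'/\ga_{n'}\to\lambda$, such that
\[\|\varphi\|_{W^{1,\infty}(B_1)}\le\al^{-C},\qquad c\ga_{n'}r_{n'}^2\le\Bigl|\int r^2f\,d\om_c\Bigr|\le\int r^2|f|\,|d\om_c|\le C\ga_{n'}r_{n'}^2 .\]
\end{lemma}
\begin{proof}
By Lemma \ref{l-ring}, we can choose $n'$ so that $\tau_0$ is not in the spectrum of $b^{n-n'}T_2^{\La_*}$. Write $K_\al*\om_c=A(r)x^\perp$ and
\[T_cf=2Af+2\int\Gamma_2^\al f\,d\om_c.\]
We let $T_c$ act on continuous functions on the union of the rings $[ar_j,r_j]$, with the norm
\[\|f\|=\sup_j\ \max(1,r_j^2/r_{n'}^2)\sup_{[ar_j,r_j]}|f| .\]
Note that $\int r^2|f|\,|d\om_c|\le C\ga_{n'}r_{n'}^2\|f\|$.

Define a simpler operator $T^\flat$ as follows. In the variable $r/r_j$, its diagonal block on ring $j$ is $\ga_jT_2^0$ for $j<n$ and $\ga_nT_2^{\La_*}$ for $j=n$. For $j>n$ it is multiplication by the real function $2A$. Ring $j'$ acts on ring $j$ through the kernel $2\Gamma_2^0$ when $j<j'\le n'$. All other blocks are zero.

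We claim that $\|T_c-T^\flat\|=o(\ga_n)$. By \eqref{Gam} we have $\Gamma_2^\al(r,r')\le Cr'/\ell$, and
\begin{equation}\label{Gexp}
|\Gamma_m^\al-\Gamma_m^0|\le C(r_</r_>)^me^{-r_>/4\ell}\qquad\text{if }m=1,2,\ \ r_>\ge\max(2r_<,\ell).
\end{equation}
The first bound shows that the integral terms among the rings $j>n$ have norm $O(\ga_nr_{n+1}/\ell)$. By \eqref{Gb}, the other discarded blocks have total norm at most
\[C\sum_{j\le n}\ga_j(r_{j+1}/r_j)^2=o(\ga_n).\]
In the retained off-diagonal blocks, \eqref{Gexp} allows us to replace $\Gamma_2^\al$ by $\Gamma_2^0$. In the diagonal blocks we use \eqref{defn} and continuity in $\La$. It remains to bound the contribution of the other rings to $A$ on a ring $j\le n$, for which we use \eqref{ang}. The smaller rings contribute $O(\ga_j(r_{j+1}/r_j)^2)$. The larger ones contribute $o(\ga_n)$ by \eqref{Gexp}, since they induce no velocity when $\al=0$. This proves the claim.

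The equation $(\ga_{n'}z+iT^\flat)f=\ga_{n'}g$ can be solved ring by ring, going outwards. Let $z$ lie on a small fixed circle about $\lambda$. Then the diagonal blocks are uniformly invertible. By the symmetry of $T_2^0$, the partial moments
\[m_l=(\ga_{n'}r_{n'}^2)^{-1}\sum_{j=n'-l}^{n'}\int r^2f\,d\om_j\]
satisfy
\[m_l=\tr(b^lz)\,m_{l-1}+O(b^{-l}\|g\|),\qquad l\ge1.\]
By Lemma \ref{l-trans}, the product $\prod_{l\ge1}\tr(b^lz)$ converges and is nonzero. Hence $\|f\|\le C\|g\|$.

Inside the circle, the only spectral point of $-iT^\flat/\ga_{n'}$ is the simple eigenvalue $\lambda$. Its eigenvector is bounded in our norm, equals $h_0(\cdot/r_{n'})$ on ring $n'$, and vanishes on the smaller rings. Its total moment $m_{n'-j_0}$ tends to
\[\int r^2h_0\,d\Omega\ \prod_{l\ge1}\tr(b^l\lambda)\ne0 .\]
Comparing Riesz projections, we obtain $f$ and $\lambda'$ with $-iT_cf=\lambda'f$ and with the stated moment bounds.

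We extend $f$ to all $r$ by $(\lambda'+2iA)f=-2i\int\Gamma_2^\al f\,d\om_c$. The first line of \eqref{Gam} shows that $\Gamma_2^\al(r,r')e^{-2i\theta}$ vanishes at $x=0$ and has Lipschitz constant at most $C\sqrt{r'}\,\ell^{-3/2}$ in $x$. Also $\sum\ga_j\sqrt{r_j}<\infty$, and $|rA'|\le C\nl2{\nabla K_\al}\nl2{\om_c}\le C/\ell$. The bound on $\varphi$ follows.
\end{proof}

\begin{proposition}\label{p-onset}
For small $\al$ there exists $t\in[0,T]$ such that $M(t)>\Y(t)$.
\end{proposition}
\begin{proof}
Suppose that $M\le\Y$ on $[0,T]$. Define $t_1$ by $e^{\mu_n\ga_nt_1}=\ep^{-1/4}$. By \eqref{eps} we have $t_1\to0$ and $\ga_nt_1\to\infty$. On $[0,t_1]$,
\[\Y(t)=\Y(0)e^{\mu_n\ga_nt}\le\ep^{3/4}<E_n.\]
The function $p=\int\zeta\varphi$ satisfies $p(0)=0$ and
\begin{equation}\label{peq}
p'-\lambda'p=\int\om_c\,U\cdot\nabla\varphi+\int\zeta\,(K_\al*\zeta+U)\cdot\nabla\varphi .
\end{equation}
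We have $\nl1\zeta\le\Y/\al$. So $|p|\le\al^{-C}\Y$, and the last integral is at most $\al^{-C}\ep^{3/2}$, by \eqref{Kb} and \eqref{amb}.

The first integral equals $-\int\varphi\,U\cdot\nabla\om_c$. It only involves the second angular mode of the radial component of $U$. In particular it vanishes for constant fields, and it is bounded by $C\ga_nr_{n'}^2\|\nabla U\|_{L^\infty(B_{1/4})}$. For the field $\nabla^\perp P$, it is a fixed nonzero multiple of $\int r^2f\,d\om_c$, because $P$ is harmonic and $\nabla^2P(0)\ne0$.

Multiply \eqref{peq} by $e^{-\lambda't}$ and integrate over $[0,t_1]$. Observe that $\re\lambda'-\mu_n\ga_n\ge c\ga_n$. The field $\ep t^\kappa\nabla^\perp P$ gives a term of modulus at least $c\ep r_{n'}^2\ga_n^{-\kappa}$. By \eqref{amb} and the choice of $\Y(0)$, the rest of $U$ gives $o(\ep r_{n'}^2\ga_n^{-\kappa})$. The last integral in \eqref{peq} and the boundary term $e^{-\lambda't_1}p(t_1)$ give $O(\al^{-C}\ep^{1+c})$. This is again $o(\ep r_{n'}^2\ga_n^{-\kappa})$ by \eqref{eps}, and we have a contradiction.
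\end{proof}

\section{Passing to the limit $\al\to0$}\label{s-limit}

We slide the barrier until it touches the graph of $M$. By Proposition \ref{p-onset}, there exist $t_*>0$ and $t_0\in(0,T]$ such that $Y=\Y(\cdot+t_*)$ satisfies
\begin{equation}\label{touch}
M\le Y\text{ on }[0,T],\qquad M(t_0)=Y(t_0).
\end{equation}
By \eqref{Mto0} we have $Y(t_0)\to0$. By \eqref{barrier}, $\Y$ reaches $E_k$ before the time
\[\frac{C\log(1/\ep)}{\ga_n}+C\sum_{j\ge k}\frac{\log(r_j/r_{j+1})}{\ga_j}.\]
The first term tends to zero by \eqref{eps}, and the series converges. Hence $t_0\to0$. We will rescale the solution near $t_0$ and show that it is $o(Y(t_0))$, in contradiction with \eqref{touch}.

Let $w=K_\al*\zeta+U$, so that $u-w$ is circular. Let $\om_j+\zeta_j$ be the image of $\om_j$ by the flow. Then $\zeta=\sum\zeta_j$, $\int\zeta_j=0$ and
\begin{equation}\label{zj}
(\partial_t+u\cdot\nabla)\zeta_j=-w\cdot\nabla\om_j .
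\end{equation}
We write $\zeta_{\le k}$, $\zeta_{>k}$ and so on for partial sums, and $\|w\|$ for the norm of $w$ in $L^\infty(B_{1/4})$. Setting $S_j=\int(\al+|x|^2)|w\cdot\nabla\om_j|$, we have
\begin{equation}\label{Mprime}
M'\le\sum_jS_j+2\int|\zeta|\,|w|\,|x| .
\end{equation}

\begin{lemma}\label{l-apriori}
Let $t\in[0,T]$ be such that $Y(t)<E_{j_0}$. Put $k=k(Y(t))$, $\ga=\ga_k$, $\varrho=(Y/\ga)^{1/4}$ and
\[\delta(t)=\frac\varrho{r_k}+\frac{r_{k+1}}\varrho\quad\text{if }k<n,\qquad\delta(t)=\frac\varrho{r_n}+\Bigl(\frac{r_{n+1}}\ell\Bigr)^{3/4}\quad\text{if }k=n.\]
Then $\delta\le2$, and the following hold at time $t$.
\begin{enumerate}
\item[(a)] $|I|+\|U\|_{L^\infty(B_{1/4})}\le C\ga^{1/2}Y$, and $S_j\le C\ga_j(1+r_j\ga^{1/2})Y$ for $j\le n$.
\item[(b)] $\nl1{\zeta_{\le j}}\le CY/r_j^2$ for $j\le k$, and $\nl1\zeta\le C\ga\varrho^2$.
\item[(c)] $\|w\|\le C\delta\ga\varrho$, and $\sum_{j>k}S_j+\int|\zeta|\,|w|\,|x|\le C\delta\ga Y$.
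\item[(d)] Each $\zeta_j$ is supported within distance $C\varrho$ of $r_j\An$.
\end{enumerate}
\end{lemma}
\begin{proof}
By definition $\varrho\le r_k$, and $\varrho\ge r_{k+1}$ if $k<n$. So $\delta\le2$.

If $k=n$, then $Y\ge\Y(0)e^{\mu_n\ga_nt}$, so $\ep t^\kappa+\al\ep\le C\ga^{1/2}Y$. If $k<n$, the same holds because $\ep\ll E_n\le Y$. Thus (a) follows from \eqref{amb}, from Lemma \ref{l-far} and from $\al\le Cr_n^2$.

By (a) and \eqref{barrier}, we have $\sum_{j\le k}S_j\le CY'$ at all times up to $t$. Integrating \eqref{zj} gives the first bound in (b). With \eqref{Kb} we obtain
\[\nl1{\zeta_{\le k}}\le C\ga\varrho^4/r_k^2,\qquad\nl\infty{K_\al*\zeta_{\le k}}+\|U\|_{L^\infty(B_{1/4})}\le C\ga\varrho^2/r_k .\]
For the smaller rings, conservation of $L^p$ norms gives
\[\nl1{\zeta_{>k}}\le C\ga r_{k+1}^2,\qquad\nl\infty{K_\al*\zeta_{>k}}\le C\ga r_{k+1}.\]
When $k=n$, these two quantities are also bounded by $CY/\ell^2$ and $CY/\ell^3$, since $\nl1\zeta\le Y/\al$. Interpolating, we bound them by $C\ga\varrho^2r_{n+1}/\ell$ and $C\ga\varrho(r_{n+1}/\ell)^{3/4}$. This proves (b) and the bound on $\|w\|$.

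Next, $\int|\zeta||w||x|\le\|w\|(\nl1\zeta M)^{1/2}\le C\delta\ga Y$. We also have
\[\sum_{j>k}S_j\le C\|w\|\,\ga\,r_{k+1}(\al+r_{k+1}^2).\]
For $k<n$ this is at most $C\|w\|\ga\varrho^3$. For $k=n$ we use $\|w\|\le CY/\ell^3$. This proves (c).

Finally, the distance from a particle of the core to the origin changes at speed at most $\|w\|$. The function $\varrho$ is increasing, and $\varrho'\ge c\ga\varrho$. So (c) implies (d).
\end{proof}

\begin{proof}[Proof of part {\rm(b)} of Theorems \ref{t-half} and \ref{t-plane}]
Along a subsequence, one of the following cases occurs.
\begin{enumerate}
\item[(A)] $\delta(t_0)\to0$. We then put $k=k(Y(t_0))$ and $Y_*=Y(t_0)$.
\item[(B)] For some $k=k(\al)\le n$, the ratio $Y(t_0)/E_k$ has a limit in $(0,\infty)$. We then put $Y_*=E_k$.
\end{enumerate}
In both cases $k\to\infty$. We may assume that $k=n$ for all $\al$, or that $k<n$ for all $\al$.

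We use the time $s=\ga_k(t-t_0)$, and we set $\zeta_j=0$ and $w=0$ for $t<0$. Since $t_0\to0$, the range of $s$ exhausts $\R$. The ratio $Y/Y_*$ converges locally uniformly to a function $y(s)$, with
\begin{equation}\label{env}
y(s)=e^{\mu_ks}\ \text{ in case (A)},\qquad y(s)\le C\min(e^{\mu_ks},e^{\mu s/b})\ \text{ in case (B)}.
\end{equation}
The estimates below hold for $s$ in an arbitrary bounded interval. In case (A) we have $\delta\to0$ and $\varrho=o(r_k)$ there. In case (B), $\varrho$ is comparable to $r_k$.

For $l\ge0$ and $j=k-l$, set
\[\zeta^l(s,x)=Y_*^{-1}r_j^4\,\zeta_j(t,r_jx),\qquad w^l(s,x)=Y_*^{-1}r_j^3\,w(t,r_jx).\]
Equation \eqref{zj} becomes
\begin{equation}\label{resc}
b^l\partial_s\zeta^l+\dive(u^l\zeta^l)=-w^l\cdot\nabla\Omega,\qquad u^l=\frac{u(t,r_jx)}{\ga_jr_j}.
\end{equation}
Let $\La=\lim\al/r_j^2$. It is zero, except possibly when $l=0$ and $k=n$.

\emph{Step 1: the rings $j>k$ disappear.} We claim that
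\begin{equation}\label{inner}
\int(\al+|x|^2)|\zeta_{>k}|=o(Y_*).
\end{equation}
In case (B) this follows from $\nl1{\zeta_{>k}}\le C\ga_kr_{k+1}^2$ and Lemma \ref{l-apriori}(d). In case (A) the supports of $\zeta_{>k}$ and $\zeta_{\le k}$ are disjoint. Arguing as in \eqref{Mprime} and using Lemma \ref{l-apriori}(c), we bound the $s$-derivative of the left side of \eqref{inner} from above by $o(Y_*)$. At time $-s_0$ that side is at most $(y(-s_0)+o(1))Y_*$. We conclude by letting $s_0\to\infty$.

\emph{Step 2: the limit equations.} By Lemmas \ref{l-far} and \ref{l-apriori}, $\zeta^l$ is bounded in $L^1$ with bounded support, and $w^l$ is bounded in $L^1(\An)$. By \eqref{resc} and the Ascoli theorem, we may assume that $\zeta^l(s)\rightharpoonup g_l(s)$ weak-$*$ for all $s$ and $l$. From \eqref{touch} and Lemma \ref{l-apriori}(b),(d) we get
\begin{equation}\label{gl}
\int(1+|x|^2)|g_l(s)|\le Cy(s).
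\end{equation}
By \eqref{inner}, the moment $Y_*^{-1}\int r^2e^{-2i\theta}\zeta_{>k-l}$ converges to
\[Q_l(s)=\sum_{l'<l}\int r^2e^{-2i\theta}g_{l'}(s).\]

Consider first $l=0$ in case (B). Then $\Omega+\zeta^0$ is a rearrangement of $\Omega$. The fields $K_\al*\zeta_{>k}$, $K_\al*\zeta_{<k}$ and $U$ are $o(\ga_kr_k)$ uniformly on $B_{1/4}$, by \eqref{Kb} and Lemma \ref{l-apriori}(a),(b). So is $K_\al*(\om_c-\om_k)$ on $\{|x|\le Cr_k\}$. Hence $w^0\to K_\La*g_0$ uniformly on $r_k^{-1}B_{1/4}$, and $g_0$ is a bounded solution of \eqref{eter} with $\nl1{g_0}\le2\nl1\Omega$.

In all the other cases $g_l$ is supported in $\An$, and $u^l\to V_\La$ uniformly near $\An$, by Lemma \ref{l-apriori}(c),(d). We identify the limit of $w^l$ in $L^1(\An)$. The field $U$ and the larger rings contribute nothing, and ring $j$ itself contributes $K_\La*g_l$. If $\La>0$, the smaller rings contribute nothing either, by \eqref{inner}.

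If $\La=0$, the rescaled $\zeta_{>j}$ has zero integral, bounded second moment, and support shrinking to the origin. Its first moment tends to $-\int xg_l$, because $I$ and the first moment of $\zeta_{<j}$ are $o(Y_*/r_j)$. By Taylor's formula, its field converges on $\An$ to a combination $v_l$ of first and second derivatives of $K$. The coefficients are linear in $\int xg_l$ and in the real and imaginary parts of $Q_l$, since $\Delta K=0$ on $\An$. Thus
\begin{equation}\label{limlin}
b^l\partial_sg_l=L_\La g_l-v_l\cdot\nabla\Omega,
\end{equation}
with $v_l=0$ if $\La>0$.

When $\La=0$ we have $\int\Omega v_l=0$, because $K*\Omega$ vanishes near the origin. Also $L_0^*x=0$. Hence $\int xg_l$ is constant in $s$, and it is zero by \eqref{gl}. So $v_l$ is the field of a point quadrupole, and it vanishes if $Q_l=0$. Testing \eqref{limlin} with $fe^{-2i\theta}$, for $f$ smooth on $[a,1]$, we obtain for $l\ge1$
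\begin{equation}\label{mode2}
b^l\frac d{ds}\int g_lfe^{-2i\theta}=\int g_l(-iT_2^0f)e^{-2i\theta}-\frac i2Q_l\int r^{-2}f\,d\Omega .
\end{equation}
Here we used \eqref{modes}, and the identity $2\int\Gamma_2^0f\,d\Omega=\frac{r^2}2\int r'^{-2}f\,d\Omega$ for $r<a$.

\emph{Step 3: in case {\rm(B)}, $g_0=0$.} By \eqref{env} and \eqref{gl}, the two-sided Laplace transforms $\widehat g_l$ and $\widehat Q_l$ exist in the strip $\mu/b<\re z<\mu_k$. There \eqref{mode2} becomes
\[\int\widehat g_l(z)\,\bigl[(b^lz+iT_2^0)f\bigr]e^{-2i\theta}=-\frac i2\widehat Q_l(z)\int r^{-2}f\,d\Omega .\]
Let $z=b^{-J}\lambda$, with $J$ an integer, be a point of the strip. Taking $l=J$ and $f=h_0$, we get $\widehat Q_J(z)=0$ by Lemma \ref{l-trans}. Taking $1\le l<J$ and $f=f_{b^lz}$, we get
\[\widehat Q_{l+1}(z)=\tr(b^lz)\,\widehat Q_l(z).\]
Since $\tr$ does not vanish, $\widehat Q_1(b^{-J}\lambda)=0$.

Now $\widehat Q_1$ is the function that Proposition \ref{p-signal} associates with $g_0$, and $\mu/b>\beta$ by the choice of $b$. If $k=n$, the strip contains the $N+1$ points with $J=3,\dots,N+3$. If $k<n$, then $\La=0$ and the strip contains the point with $J=N+3$, which lies on $[(1-\rho_0)\lambda,\lambda]$. In both situations Proposition \ref{p-signal} forces $g_0=0$.

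\emph{Step 4: every $g_l$ vanishes.} We argue by induction, starting from $l=0$ in case (A) and from $l=1$ in case (B). If $g_{l'}=0$ for all $l'<l$, then $v_l=0$. By \eqref{limlin} and Lemma \ref{l-liou}, either $g_l=0$, or $\La\in\Kc$ and the total variation of $g_l$ is a positive multiple of $\exp(b^{-l}\re\lambda_\La\,s)$ on all of $\R$. In case (B), no such exponential is compatible with \eqref{env} and \eqref{gl}. In case (A) it would require $b^{-l}\re\lambda_\La=\mu_k$, which our choice of $\mu_n$ and $\mu$ excludes. So $g_l=0$.

\emph{Step 5: conclusion.} We now know that $w^l(s)\to0$ in $L^1(\An)$ for all $l$ and $s$. Hence $S_{k-l}=o(\ga_kY_*)$. By Lemma \ref{l-apriori}(a), the sum of $S_{k-l}$ over $l\ge l_0$ is at most $C(b^{-l_0}+o(1))\ga_kY$. Therefore
\[\sum_{j\le k}S_j=o(\ga_kY_*).\]
The remaining terms in \eqref{Mprime} are also $o(\ga_kY_*)$. In case (A) this is Lemma \ref{l-apriori}(c). In case (B) they are bounded by $C\|w\|\ga_kr_k^3$, and $\|w\|=o(\ga_kr_k)$ because $g_0=0$.

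All these terms are $O(\ga_kY_*)$, uniformly for bounded $s$. We integrate \eqref{Mprime} over $-s_0\le s\le0$ and use dominated convergence. With \eqref{touch}, this gives
\[0<y(0)=\lim\frac{M(t_0)}{Y_*}\le y(-s_0).\]
The right side tends to $0$ as $s_0\to\infty$. This contradiction proves (b), and completes the proof of both theorems.
\end{proof}

\section{Comments and open problems}

We have shown that the vanishing viscosity limit may exist while no limit of $\al$-Euler solutions agrees with it. We close with three remarks.

First, in Theorem \ref{t-half} the discrepancy is caused by the wall. Suppose that we move the wall to distance $1+h$ from the center, with $h>0$. The computation of Section \ref{s-amb} then gives $|\mathbf R\om_0|\le C_he^{-h/\ell}$ on $B_1$. We have $\nabla\om_0\in L^{4/3}$ and $\nl4{K_\al}\le C\ell^{-1/2}$. With \eqref{Rb} this yields
\[\frac d{dt}\nl1{q-\om_0}\le C_h\ell^{-1/2}\nl1{q-\om_0}+C_he^{-h/\ell}.\]
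So $q_\al\to\om_0$, and the two limits agree.

Second, as in \cite{BILN}, it is the initial potential vorticity that we keep independent of $\al$, and this convention matters. Prescribing the filtered velocity $u_\al(0)=u_0$ would formally give a stationary solution. Its potential vorticity $(1-\al\Delta)\om_0$, however, is not a bounded measure.

Third, several questions remain. We do not know whether the whole family $u_\al$ converges in our examples. Our vorticity changes sign, and an example with non-negative vorticity, or with a vortex sheet carried by a smooth curve, would be of interest. Finally, our flow is not Lipschitz at its center, so the no-slip vanishing viscosity problem for smooth Euler flows is not affected by these results.

\end{document}
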